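# Topological entropy is discontinuous for partially hyperbolic diffeomorphisms in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saghin and Yang conjectured that topological entropy is continuous on the space of partially hyperbolic diffeomorphisms with one-dimensional center, and in particular in dimension three. We disprove both conjectures, even in the $C^\infty$ topology and for absolute partial hyperbolicity. On a fixed closed 3-manifold, every bounded upper semicontinuous function on $[0,1]$ is, up to an additive constant, the entropy of a smooth path of partially hyperbolic diffeomorphisms. Upper semicontinuity is known to be necessary, so this is optimal. The construction also shows that approximation of entropy by horseshoes and Katok's intermediate entropy property fail in this class.

## 1. Introduction

A diffeomorphism $f$ of a closed manifold $M$ is *(absolutely) partially hyperbolic* if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and constants $C\ge1$, $0<\lambda_s<\lambda_c'\le1\le\lambda_c''<\lambda_u$ such that, for $n\ge0$,
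$$\|Df^n|_{E^s}\|\le C\lambda_s^n,\quad \|Df^{-n}|_{E^c}\|\le C(\lambda_c')^{-n},\quad \|Df^n|_{E^c}\|\le C(\lambda_c'')^n,\quad \|Df^{-n}|_{E^u}\|\le C\lambda_u^{-n}.$$
This implies the usual pointwise notion. Write $\mathrm{PH}^\infty(M)$ for the set of such $C^\infty$ diffeomorphisms with $\dim E^c=1$.

### Previous results

Hua, Saghin and Xia [HSX] asked when the topological entropy of such systems is continuous. Their main tool was $\chi_u(f)$, the maximal exponential growth rate of the volume of unstable disks. For one-dimensional center they proved that entropy is locally constant if the strong foliations stably carry unique nontrivial homology classes. They also gave a discontinuous example with two-dimensional center; see [RSY] for flows with two-dimensional center.

For one-dimensional center, Liao, Viana and Yang [LVY] proved that entropy is always upper semicontinuous in the $C^1$ topology. Saghin and Yang [SY] proved continuity near time-one maps of Anosov flows and stated two conjectures.

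> **Conjectures 1 and 2 of [SY].** Topological entropy is continuous on the space of $C^1$ partially hyperbolic diffeomorphisms with one-dimensional center. In particular, it is continuous on the space of three-dimensional partially hyperbolic diffeomorphisms.

Continuity has since been proved for certain robustly transitive systems with minimal strong foliations [YZ], at transitive systems with bounded center expansion [Wu], and near mostly expanding systems with minimal stable foliation [Z]. To our knowledge both conjectures have remained open.

### New results

We construct a closed connected 3-manifold $M$ for which the following holds.

**Theorem A.** *Let $Q>1$. For every sufficiently large $h_0$ there is $f_*\in\mathrm{PH}^\infty(M)$ with the following property. For every $C^\infty$ neighborhood $\mathcal V$ of $f_*$ and every upper semicontinuous function $\mathfrak h:[0,1]\to[h_0,Qh_0]$, there is a $C^\infty$ family $(f_s)_{s\in[0,1]}$ in $\mathcal V\cap\mathrm{PH}^\infty(M)$ such that*
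$$h_{top}(f_s)=\chi_u(f_s)=\mathfrak h(s)\qquad\text{for all }s.$$

Both conjectures are therefore false. Entropy can drop by an arbitrarily large factor under arbitrarily $C^\infty$-small perturbations, and it can be discontinuous at a dense set of parameters of a smooth path. Together with [LVY], the theorem shows that, up to additive constants, the entropy functions of smooth paths in $\mathrm{PH}^\infty(M)$ are exactly the bounded upper semicontinuous functions. Products with sufficiently strong hyperbolic toral automorphisms give discontinuity with one-dimensional center in every dimension $d\ge5$.

Theorem A follows from a realization theorem. Let $T$ be the shift on $\Omega_m=\{1,\dots,m\}^{\mathbb Z}$.

**Theorem B.** *Let $\delta>0$. For every sufficiently large $m$ there are $f_*\in\mathrm{PH}^\infty(M)$ and a topological embedding $\Pi:\Omega_m\to M$ such that $f_*^{40}\circ\Pi=\Pi\circ T$, the sets $f_*^i\Pi(\Omega_m)$, $0\le i<40$, are disjoint, and the following holds.*

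*Let $Z\subset[0,1]\times\Omega_m$ be a closed set whose slices $Z_s$ are subshifts or empty. Put $\Lambda_s=\bigcup_{i=0}^{39}f_*^i\Pi(Z_s)$. Then every $C^\infty$ neighborhood of $f_*$ contains a $C^\infty$ family $f_s\in\mathrm{PH}^\infty(M)$ such that:*

1. *$f_s=f_*$ on $\Lambda_s$, and the center Lyapunov exponent of $f_s$ vanishes on $\Lambda_s$;*
2. *every ergodic measure of $f_s$ not carried by $\Lambda_s$ has entropy at most $\delta\log m$.*

**Corollary C.** *For every $Q>1$ there is $f\in\mathrm{PH}^\infty(M)$ with positive entropy and a unique measure of maximal entropy, such that this measure has zero center exponent and every other ergodic measure has entropy at most $h_{top}(f)/Q$.*

In particular, hyperbolic horseshoes do not approximate the entropy of $f$, in contrast with Katok's theorem for surfaces [K]. Katok's intermediate entropy conjecture, that every value in $[0,h_{top}(f))$ is the entropy of an ergodic measure, also fails for $f$. Lin and Tian [LT] recently disproved that conjecture for general diffeomorphisms. Their examples are the identity outside a solid torus, so they are not partially hyperbolic. The case of one-dimensional center is recorded as open in [Z].

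We make no claim about dimension four, or about continuity at transitive or volume-preserving systems.

### The idea

Destroying a horseshoe by a small drift in a neutral direction is an old idea ([M], [HSX, §5]). A drift vanishing exactly on a prescribed subshift is used in [LT]. The difficulty here is global. The splitting must exist on the whole manifold, and orbits that drift off the horseshoe must not return and recover its entropy.

Our manifold contains a torus, and each crossing of it expands the unstable direction by a large factor $K$. The entropy of a measure is thus at most its crossing frequency times $\log K$, plus a constant. At the torus we put a gate with a small window. The orbits of a horseshoe pass through the window once every 40 iterates. An orbit that is delayed misses the window and has to wait. A coordinate $k$, which is carried from each crossing to the next, records the wait and prevents the orbit from using the window again. Outside the window, crossing is very slow.

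The manifold is a variant of the one of Bonatti and Langevin [BL]. Our map involves a twist along a transverse torus, an idea due to Bonatti, Parwani and Potrie [BPP] and developed in [BZ, BGHP]. The horseshoe is found by the anti-integrable method of [AA]. No results from these papers are needed.

## 2. The construction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$.

### 2.1. The manifold

Let $\Sigma=\mathbb{RP}^1\times\mathbb{RP}^1$, with coordinates $p=\tan\alpha$ and $q=\tan\beta$ in $\mathbb R\cup\{\infty\}$. Put
$$L(p,q)=(e^2p,e^4q),\qquad \iota(p,q)=(1/p,1/q).$$
Then $\iota L\iota=L^{-1}$. The map $L$ has a source $(0,0)$, a sink $(\infty,\infty)$, and two saddles $(0,\infty)$ and $(\infty,0)$. The functions
$$k=\log|q/p|,\qquad j=\tfrac12\log|pq|$$
satisfy $k\circ L=k+2$ and $j\circ L=j+3$. Away from the source and the sink, $k$ is continuous with values in $[-\infty,\infty]$.

Fix a smooth even function $\nu\ge0$ with $\nu=0$ on $[-300,300]$, $|\nu'|\le\frac12$, and $\nu'=\frac12$ near $+\infty$. Set $\varrho=e^{j+\nu(k)}$. Near the coordinate axes $\varrho$ is a constant multiple of $|p|$ or $|q|$. So it extends to a smooth positive function on $\mathbb R^2\setminus\{0\}$, homogeneous of degree one. Put $\varrho(0)=0$.

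The disks $\Delta=\{\varrho\le e^{-1}\}$ and $\iota\Delta$ are disjoint, because $\varrho\ge\sqrt{|pq|}$. Let $Y$ be $\Sigma$ with the open disk $\{\varrho<e^{-60}\}$ and its image under $\iota$ removed. On $Y\times\mathbb T$, with fiber coordinate $z$, introduce coordinates near the two boundary tori:
$$\begin{array}{llll}
\text{over }\Delta\ (\textit{source side}):& x=z,& y=\arg(p,q),& t=60+\log\varrho\in[0,59];\\
\text{over }\iota\Delta\ (\textit{sink side}):& x=\arg\iota(p,q),& y=z,& t=-60-\log\varrho\circ\iota\in[-59,0].
\end{array}$$
Identify boundary points with the same coordinates $(x,y,0)$. The result is the closed connected manifold $M$. Its smooth structure near the glued torus is given by the *neck* $\{(x,y,t)\}=\mathbb T^2\times[-59,59]$.

On the neck put
$$k_-=-\log|\tan x|,\qquad k_+=\log|\tan y|.$$
Then $k=k_+$ on the source side and $k=k_-$ on the sink side. Where $|k|\le300$,
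$$t=j+60\ \text{ on the source side},\qquad t=j-60\ \text{ on the sink side}.\tag{1}$$

Let $\psi^r$ be the flow induced on the circle of directions $\mathbb T$ by $\mathrm{diag}(1,e^{2r})$, so that $\tan\psi^r(y)=e^{2r}\tan y$. Write $\psi=\psi^1$. Define a smooth function $\ell:\mathbb T\to[2,4]$ by
$$\ell(\arg(p,q))=\log\frac{\varrho(L(p,q))}{\varrho(p,q)}=3+\nu(k+2)-\nu(k).$$
Note that $\ell(y)=3$ if $|k_+|\le298$, and $\ell(\psi^{-1}x)=3$ if $|k_-|\le298$.

### 2.2. The map away from the gate

Let $m\in\mathbb N$ and $K=16\pi m$. The functions
$$G=\log|\cos\alpha|-\log|\cos\beta|,\qquad H=\log|\sin\alpha|-\log|\sin\beta|$$
are smooth on $\mathbb R^2$ and $\iota(\mathbb R^2)$ respectively, and $G-H=k$. Fix a smooth function $E$ on $\Sigma$ equal to $G$ near $\Delta$ and to $H$ near $\iota\Delta$. Define $\mathbb T$-valued functions
$$a=z-K(G-E),\qquad b=z-K(H-E).$$
Then
$$b=a+Kk,\qquad a=x\text{ on the source side},\qquad b=y\text{ on the sink side}.\tag{2}$$

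In the coordinates $(p,q,a)$ on $\mathbb R^2\times\mathbb T$, define
$$F=L\times\mathrm{id},\qquad X=X_0:=p\partial_p+q\partial_q.$$
In the coordinates $(p,q,z)$ these read
$$F(p,q,z)=(L(p,q),\,z+K\tau(p,q)),\qquad X=X_0+K\,X_0(G-E)\,\partial_z,$$
where $\tau=(G-E)\circ L-(G-E)$. Both extend smoothly to $\Sigma\times\mathbb T$, since
$$G\circ L-G=\tfrac12\log\frac{1+e^8q^2}{1+q^2}-\tfrac12\log\frac{1+e^4p^2}{1+p^2},\qquad X_0G=\sin^2\beta-\sin^2\alpha .$$
The field $X$ has no zeros over $Y$: it is vertical and nonzero over the saddles. It equals $\partial_t$ on the neck. Moreover,
$$F_*X=X,\qquad Xa=Xb=0,\qquad a\circ F=a,\qquad b\circ F=b+2K=b.$$
The last equality holds because $2K\in2\pi\mathbb Z$. Hence, for a point whose image lies on the same side of the neck,
$$F(x,y,t)=\begin{cases}(x,\ \psi y,\ t+\ell(y))&\text{on the source side},\\ (\psi^{-1}x,\ y,\ t+\ell(\psi^{-1}x))&\text{on the sink side}.\end{cases}\tag{3}$$

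### 2.3. The gate

Fix $J\in\mathbb N$ and put $\kappa=\frac18(\frac23)^J$. The *window* is the open set $W=\bigcup_{i=-6}^{6}W_i\subset\mathbb T^2$, where
$$W_i=\{|k_+-2i|<\tfrac12,\ |k_--80-2i|<\tfrac12\}.$$
Let $W'\subset W$ be the compact set obtained by replacing "$<\frac12$" with "$\le\frac14$". The compact sets
$$\mathcal C=\{k_-\ge-300,\ k_+\le300\},\qquad \Gamma=\{k_-=-\infty\}\cup\{k_+=+\infty\}$$
are disjoint, and $W\subset\mathcal C$. So we can fix a smooth $g:\mathbb T^2\to[0,1]$ with
$$g=1\text{ on }W',\qquad g=0\text{ on }\mathcal C\setminus W,\qquad g\le\kappa\text{ outside }W,\qquad g>0\text{ on }\Gamma.\tag{4}$$

Fix smooth functions $\gamma,\chi,\lambda:\mathbb R\to[0,1]$ such that:

- $\gamma(0)=1$, $\gamma>0$ exactly on $(-20,20)$, and $|\gamma'|\le\frac1{15}$;
- $\chi=0$ on $(-\infty,-20]$, $\chi=1$ on $[20,\infty)$, and $|\chi'|\le\frac1{15}$;
- $\lambda=1$ on $(-\infty,40]$ and $\lambda=0$ on $[41,\infty)$.

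A *brake* is a smooth function $\varepsilon:M\to[0,\frac1{100}]$ whose first partial derivatives in the neck coordinates have absolute value at most $\frac1{100}$. Given a brake, put
$$\sigma_0=(1-\chi(t))\,\ell(\psi^{-1}x)+\chi(t)\,\ell(y),\qquad \sigma=\sigma_0\cdot\big(1-\gamma(t)(1-g(x,y))\big)\cdot\big(1-\gamma(t)\varepsilon\big).$$
Since $\frac2{15}+\frac4{15}+4(\frac1{1500}+\frac1{100})<\frac12$, we have
$$g\le\sigma\le\sigma_0\le4,\qquad \sigma(x,y,0)\le4g(x,y),\qquad |\partial_t\sigma|\le\tfrac12.\tag{5}$$

On the part $|t|<54$ of the neck define
$$f(x,y,t)=\big(\psi^{-\lambda(\bar t)}x,\ \psi^{\lambda(-\bar t)}y,\ \bar t\big),\qquad \bar t=t+\sigma(x,y,t).\tag{6}$$
Outside the part $|t|\le45$ of the neck put $f=F$. By (3), the two definitions agree on their overlap.

Formula (6) is the composition of $(x,y,t)\mapsto(x,y,t+\sigma)$ with $(x,y,t)\mapsto(\psi^{-\lambda(t)}x,\psi^{\lambda(-t)}y,t)$. Both are diffeomorphisms of $\mathbb T^2\times\mathbb R$. So $f:M\to M$ is a local diffeomorphism, hence a covering. A point with $t=0$ has exactly one preimage. Therefore $f$ is a $C^\infty$ diffeomorphism.

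We write $f_*$ for the map with $\varepsilon=0$.

**Order of choices.** The manifold is fixed. The gate depends only on $J$, and $m$ is chosen after $J$. A constant is *uniform* if it does not depend on $m$, on the brake, or on the point of $M$. It may depend on $J$. The constants implicit in $O(\cdot)$ and $\asymp$ are uniform.

## 3. Partial hyperbolicity

**Proposition 1.** *Given $J$, for all sufficiently large $m$ and every brake, $f$ is partially hyperbolic with $(\lambda_s,\lambda_c',\lambda_c'',\lambda_u)=(\frac27,\frac25,\frac52,\frac72)$.*

### 3.1. A coframe

Call a 1-form over a compact part of $Y$ *uniform* if its coefficients in the coframe $(d\alpha,d\beta,dz/K)$ are continuous functions of the base point, independent of $K$. We allow forms defined only up to sign. Consider the uniform forms
$$\begin{aligned}
\xi_0&=\sin\alpha\sin\beta\,\frac{db}K=\sin\alpha\sin\beta\Big(\frac{dz}K+dE\Big)-\cos\alpha\sin\beta\,d\alpha+\sin\alpha\cos\beta\,d\beta,\\
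\zeta_0&=\cos\alpha\cos\beta\,\frac{da}K=\cos\alpha\cos\beta\Big(\frac{dz}K+dE\Big)+\sin\alpha\cos\beta\,d\alpha-\cos\alpha\sin\beta\,d\beta.
\end{aligned}$$
Both annihilate $X$. The $2\times2$ minors of the displayed coefficients are
$$\sin\beta\cos\beta,\qquad-\sin\alpha\cos\alpha,\qquad\sin^2\beta-\sin^2\alpha.$$
They vanish simultaneously only at the source and the sink. Thus $\xi_0,\zeta_0$ are independent over $Y$, and every uniform form annihilating $X$ is $O(|\xi_0|+|\zeta_0|)$.

By a partition of unity, choose a uniform form $\eta$ with $\eta(X)=1$ and $\eta=dt$ on the neck.

By (2), we have the following expressions, up to factors of absolute value $\asymp1$:
$$\begin{array}{lll}
\text{source side:}&\xi_0\sim dy+\sin y\cos y\,\dfrac{dx}K,&\zeta_0\sim\dfrac{dx}K;\\[2mm]
\text{sink side:}&\xi_0\sim\dfrac{dy}K,&\zeta_0\sim dx+\sin x\cos x\,\dfrac{dy}K.
\end{array}\tag{7}$$
For example, the first factor has absolute value $(p^2+q^2)/\sqrt{(1+p^2)(1+q^2)}$.

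Partition $M$ into four regions, and define $\xi,\zeta$ on them as follows.

| Region | $\xi$ | $\zeta$ |
|---|---|---|
| $R_-=\{-50\le t<-30\}$ | $dy/\sqrt K$ | $dx$ |
| $R_0=\{-30\le t\le30\}$ | $dy$ | $dx$ |
| $R_+=\{30<t\le50\}$ | $dy$ | $dx/\sqrt K$ |
| $P=$ the rest of $M$ | $\xi_0$ | $\zeta_0$ |

Put $\|v\|=\max(|\xi(v)|,|\eta(v)|,|\zeta(v)|)$. This norm is discontinuous in the base point, but for fixed $m$ it is comparable to a Riemannian norm.

Since $0\le\sigma\le4$, each step of an orbit either stays in its region or moves to the next one in the cycle
$$P\to R_-\to R_0\to R_+\to P.$$
For $v\in T_wM$ write $\bar w=f(w)$ and $\bar v=Df(v)$. Bars also denote the coordinates of $\bar w$.

**Lemma 2.** *There are functions $A,B>0$ and $c\in[\frac12,\frac32]$ of $w$ such that*
$$\xi(\bar v)=\pm A\big(\xi(v)+O(K^{-1/2}\|v\|)\big),\tag{8}$$
$$\zeta(v)=\pm B\big(\zeta(\bar v)+O(K^{-1/2}\|\bar v\|)\big),\tag{9}$$
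$$\eta(\bar v)=c\,\eta(v)+O\big(\min\{|\xi(v)|+|\zeta(v)|,\ |\xi(\bar v)|+|\zeta(\bar v)|\}\big).\tag{10}$$
*The multipliers are given by the following table. In particular, they have a uniform positive lower bound.*

| Step | $A$ | $B$ |
|---|---|---|
| $P\to P$ | $\left\lvert\dfrac{\sin\bar\alpha\sin\bar\beta}{\sin\alpha\sin\beta}\right\rvert$ | $\left\lvert\dfrac{\cos\alpha\cos\beta}{\cos\bar\alpha\cos\bar\beta}\right\rvert$ |
| $P\to R_-$ | $\asymp\sqrt K$ | $\asymp1\ (\dagger)$ |
| $R_-\to R_-$ | $\asymp1\ (\dagger)$ | $\psi'(\bar x)$ |
| $R_-\to R_0$ | $\sqrt K\,\psi'(y)$ | $\psi'(\bar x)$ |
| $R_0\to R_0$ | $\psi'(y)$ | $\psi'(\bar x)$ |
| $R_0\to R_+$ | $\psi'(y)$ | $\sqrt K\,\psi'(\bar x)$ |
| $R_+\to R_+$ | $\psi'(y)$ | $\asymp1\ (\dagger)$ |
| $R_+\to P$ | $\asymp1\ (\dagger)$ | $\asymp\sqrt K$ |

*Proof.* In the entries not marked $(\dagger)$, the errors in (8) and (9) are zero. For $P\to P$ this holds because $F$ preserves $da$ and $db$. The two ratios in that row extend to positive continuous functions on $\Sigma$. The entries involving $\psi'$ follow from $\bar y=\psi y$ or $x=\psi\bar x$. The two entries $\asymp\sqrt K$ follow from (3) and (7), since $\bar y=y$ for $P\to R_-$ and $\bar x=x$ for $R_+\to P$.

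The four marked entries are checked as follows.

- For $R_-\to R_-$ we have $\bar y=\psi^{\lambda(-\bar t)}y$, so $d\bar y=(\psi^{\lambda(-\bar t)})'(y)\,dy+O(|d\bar t|)$. Here $d\bar t=dt+O(|dx|)=O(\|v\|)$. Dividing by $\sqrt K$ gives (8).
- For $R_+\to R_+$ we have $x=\psi^{\lambda(\bar t)}\bar x$, so $dx=(\psi^{\lambda(\bar t)})'(\bar x)\,d\bar x+O(\|\bar v\|)$. Dividing by $\sqrt K$ gives (9).
- For $R_+\to P$, (3) and (7) give $\xi(\bar v)\sim\psi'(y)\,dy+O(|dx|/K)$, and $|dx|/K\le K^{-1/2}\|v\|$.
- For $P\to R_-$, they give $\zeta(v)\sim\psi'(\bar x)\,d\bar x+O(|d\bar y|/K)$, and $|d\bar y|/K\le K^{-1/2}\|\bar v\|$.

It remains to prove (10). For $P\to P$, the form $F^*\eta-\eta$ is uniform and annihilates $X$. The two quantities in the minimum are comparable, so (10) holds with $c=1$.

For every other step, both endpoints lie in the neck and
$$d\bar t=(1+\partial_t\sigma)\,dt+\partial_x\sigma\,dx+\partial_y\sigma\,dy,$$
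with uniformly bounded coefficients. Take $c=1+\partial_t\sigma$. If $\partial_y\sigma\ne0$, then $t>-20$ and $\bar y=\psi y$. At both endpoints we then have $dy=O(|\xi|+|\zeta|)$. Indeed $dy=\xi$ on $R_0\cup R_+$, and on the source side of $P$ the form $dy$ is uniform and annihilates $X$. If $\partial_x\sigma\neq0$, then $t<20$ and $x=\psi\bar x$, and the same argument applies to $dx$. ∎

### 3.2. Growth of the multipliers

**Lemma 3.** *There is a uniform $c_0\in(0,1]$ such that, for large $m$, along every orbit segment of $n$ steps,*
$$\prod A\ge c_04^n\qquad\text{and}\qquad\prod B\ge c_04^n.$$

*Proof.* We first show that during an uninterrupted stay in one region, all but a uniformly bounded number of steps have $A\ge4$ and $B\ge4$.

In $R_\pm$ we have $\sigma\ge2$, so the length of the stay is bounded.

In $P$, the base point follows an orbit of $L$ inside $Y$. The values of $(A,B)$ at the two saddles are $(e^2,e^4)$ and $(e^4,e^2)$, so $A,B\ge4$ near the saddles. For any $N>1$, the number of iterates at which $|p|$ or $|q|$ lies in $[1/N,N]$ is bounded in terms of $N$. If $N$ is large, every other iterate is close to a fixed point of $L$. That fixed point is a saddle, because $Y$ omits neighborhoods of the source and the sink.

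In $R_0$, both $k_-$ and $k_+$ increase by 2 at each step. Since $g>0$ on $\Gamma$ and $\psi'(0)=\psi'(\pi)=e^2$, there are uniform $k_0,g_0>0$ such that:

- $g\ge g_0$ if $k_+\ge k_0$ or $k_-\le-k_0$;
- $A,B\ge4$ if $k_+\le-k_0$ and $k_-\ge k_0$.

By (5), a step of the first kind increases $t$ by at least $g_0$, so there are at most $60/g_0+1$ of them. A step of neither kind has $|k_+|<k_0$ or $|k_-|<k_0$, so there are at most $2k_0+2$ of them. This proves the claim.

An orbit segment with no step $R_-\to R_0$ makes at most one stay in each region. Since $A$ has a uniform lower bound, such a segment satisfies $\prod A\ge c_04^n$ for a uniform $c_0\in(0,1]$. Cut a general segment at its steps $R_-\to R_0$. At each of those steps $A\asymp\sqrt K$, so $A\ge4/c_0$ for large $m$. Multiplying the estimates gives the bound for $A$. For $B$, cut at the steps $R_0\to R_+$ instead. ∎

### 3.3. Proof of Proposition 1

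Define weights
$$\phi_u(w)=\inf_{n\ge0}4^{-n}\prod_{i=0}^{n-1}A(f^iw),\qquad \phi_s(w)=\inf_{n\ge0}4^{-n}\prod_{i=1}^{n}B(f^{-i}w).$$
By Lemma 3 they take values in $[c_0,1]$. By their definition,
$$A(w)\phi_u(\bar w)\ge4\phi_u(w),\qquad B(w)\phi_s(w)\ge4\phi_s(\bar w).$$
For a constant $c_1>0$, put
$$U=\phi_u|\xi|,\qquad V=c_1|\eta|,\qquad S=\phi_s|\zeta|,\qquad |v|=\max(U(v),V(v),S(v)).$$
First choose a uniform $c_1$ small enough to control the error in (10). Then take $m$ large enough to control the errors in (8) and (9). We obtain
$$U(\bar v)\ge4U(v)-\tfrac12|v|,\qquad S(v)\ge4S(\bar v)-\tfrac12|\bar v|,\qquad V(\bar v)\le\tfrac52|v|,\qquad V(v)\le\tfrac52|\bar v|.\tag{11}$$

Let $\mathcal U=\{v\ne0:U(v)=|v|\}$. These inequalities have two consequences.

(a) *If $\bar v\notin\mathcal U$, then $|\bar v|\le\frac52|v|$.* Indeed, either $|\bar v|=V(\bar v)$, or $|\bar v|=S(\bar v)$ and then $\frac72|\bar v|\le S(v)$.

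(b) *If $v\in\mathcal U$, then $|\bar v|\ge\frac72|v|$ and $\bar v\in\mathcal U$.* The inequality follows from (11), and the inclusion then follows from (a).

Fix $w$, and consider the plane $Df^{-n}(\ker\xi_{f^nw})\subset T_wM$. By (b), its vectors stay outside $\mathcal U$ up to time $n$. By (a), they satisfy $|Df^iv|\le(\frac52)^i|v|$ for $0\le i\le n$. Any accumulation plane as $n\to\infty$ satisfies this for all $i\ge0$. Vectors of $\mathcal U$ grow faster, so that plane is the whole subspace
$$E^{cs}(w)=\{v:\sup_{n\ge0}(\tfrac25)^n|Df^nv|<\infty\}.$$
This plane field is invariant. It is also characterized by the closed condition that $Df^n$ increases Riemannian length by at most $C(\frac52)^n$ for all $n\ge0$, with $C$ independent of $w$. Hence it is continuous.

Next, push forward to $w$ a vector of $\mathcal U$ based at $f^{-n}w$, normalize it, and pass to a limit. By (b), this gives a line $E^u(w)$ on which $|Df^{-i}v|\le(\frac27)^i|v|$ for all $i\ge0$. The subspace of vectors whose backward iterates decay at this rate meets $E^{cs}(w)$ trivially. So it equals $E^u(w)$, and $E^u$ is invariant and continuous for the same reasons.

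The system (11) is unchanged on exchanging $f$ with $f^{-1}$ and $U$ with $S$. We thus also obtain a plane field $E^{cu}$ and a transverse line field $E^s$, with the time-reversed estimates. The growth rates give $E^u\subset E^{cu}$ and $E^s\subset E^{cs}$. Hence $E^c=E^{cs}\cap E^{cu}$ is a line field, and $E^s\oplus E^c\oplus E^u$ is the required splitting. ∎

## 4. A horseshoe through the window

**Proposition 4.** *There is an embedding $\Pi:\Omega_m\to M$ with $f_*^{40}\circ\Pi=\Pi\circ T$, such that the sets $f_*^i\Pi(\Omega_m)$, $0\le i<40$, are disjoint. Let $m$ be large, let $\Lambda$ be a compact $f_*$-invariant subset of their union, and let the brake vanish on $\Lambda$. Then $f=f_*$ on $\Lambda$, and the center exponent of $f$ vanishes on $\Lambda$.*

*Proof.* Put $\Theta(r)=\arctan e^r\in(0,\frac\pi2)$, so that $\psi^s\Theta(r)=\Theta(r+2s)$ and $|\Theta'|\le\frac12$. For $r,r'\in I=[-\frac14,\frac14]$ and integers $|i|\le16$, define points of the neck
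$$w_i(r,r')=\big(\psi^{-\min(i,13)}\Theta(-80-r),\ \psi^{\max(i,-14)}\Theta(r'),\ 3i\big).$$

For $\varepsilon=0$ we have $\sigma=3$ at all these points. Indeed, if $|i|\le6$, then $k_-=80+r+2i$ and $k_+=r'+2i$, so $(x,y)\in W'$ and $\sigma=\sigma_0=3$. If $i\ge7$, then $\sigma=\ell(y)=3$. If $i\le-7$, then $\sigma=\ell(\psi^{-1}x)=3$. Since $\lambda(3i)=1$ for $i\le13$ and $\lambda(3i)=0$ for $i\ge14$, formula (6) gives
$$f_*w_i(r,r')=w_{i+1}(r,r')\qquad(-16\le i<16).$$

Let $r_{-1},r_0,r_1\in I$. By (1) and (2), the point $w_{16}(r_{-1},r_0)$ lies over $\{p,q>0\}$ and has
$$j=-12,\qquad k=r_0+32,\qquad b=\Theta(-106-r_{-1})+Kr_0\pmod{2\pi}.$$
Its next eight iterates are given by $F$. They lead to $j=12$ and $k=r_0+48$, with the same $b$. The point $w_{-16}(r_0,r_1)$ also lies over $\{p,q>0\}$ and has
$$j=12,\qquad k=r_0+48,\qquad b=\Theta(r_1-28).$$
Therefore $f_*^{40}w_0(r_{-1},r_0)=w_0(r_0,r_1)$ whenever
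$$Kr_0+\Theta(-106-r_{-1})-\Theta(r_1-28)\in2\pi\mathbb Z.$$

For $\omega\in\Omega_m$, consider the equations
$$r_i=\frac{2\pi\omega_i+\Theta(r_{i+1}-28)-\Theta(-106-r_{i-1})}{K},\qquad i\in\mathbb Z.\tag{12}$$
The right side has absolute value at most $\frac18+\frac1{32}$. It defines a contraction of $I^{\mathbb Z}$ in the supremum metric, with constant $1/K$. So (12) has a unique solution in $I^{\mathbb Z}$. This solution is shift-equivariant. As a uniform limit of the successive approximations, it is continuous in $\omega$ for the product topologies.

Put $\Pi(\omega)=w_0(r_{-1},r_0)$. Then $f_*^{40}\Pi=\Pi T$. The orbit of $\Pi(\omega)$ determines $(r_i)$, and hence $\omega$ by (12), so $\Pi$ is an embedding. On $f_*^i\Pi(\Omega_m)$ we have $j=-60+3i$ modulo $120$, which gives the disjointness.

Finally, suppose $\varepsilon=0$ on $\Lambda$. Then $f=f_*$ on $\Lambda$ by construction. Near each point of $\Lambda$ in the neck we have $\sigma\le\sigma_0=3$, with equality at that point. So $d\sigma=0$ there. By (1), the covectors $dt$ in the neck and $dj$ outside it form a continuous nonzero covector field along $\Lambda$, and it is $Df$-invariant. Such a field annihilates $E^s$ and $E^u$, and so is nonzero on $E^c$. Hence $\|Df^n|_{E^c}\|$ is bounded above and away from zero on $\Lambda$. ∎

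## 5. All other measures have small entropy

A *crossing* is a point of the set
$$\mathcal X=\{(x,y,t):t\le0<t+\sigma(x,y,t)\}.$$
At a crossing $-4<t\le0$.

**Lemma 5.** *There is a uniform $C$ such that, for large $m$, every ergodic measure $\mu$ of $f$ satisfies $h_\mu(f)\le\mu(\mathcal X)\log K+C$.*

*Proof.* By Lemma 2, $\|\bar v\|=O(\max(1,A)\|v\|)$. Here the error term in (9) is absorbed into the left side for large $m$. We have $A=O(1)$, except at steps $P\to R_-$ and $R_-\to R_0$, where $A=O(\sqrt K)$.

Between two steps of the same exceptional kind there is a crossing. So each kind has frequency at most $\mu(\mathcal X)$ along almost every orbit. The unstable exponent is therefore at most $\mu(\mathcal X)\log K+O(1)$. The center exponent is at most $\log\frac52$. Ruelle's inequality [R], which bounds entropy by the sum of the positive exponents, gives the result. ∎

**Proposition 6.** *Let $\mu$ be an ergodic measure of $f$. Then $\mu(\mathcal X)\le1/J$ or $\mu\{\varepsilon=0\}>0$.*

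*Proof.* We may assume $\mu(\mathcal X)>0$. Then almost every orbit has infinitely many crossings in both time directions.

**Step 1: three types of crossing.** The map $t\mapsto t+\sigma(x,y,t)$ is increasing, and it fixes $0$ if $g(x,y)=0$. So $g>0$ at a crossing. By (4), each crossing has at least one of the following types:
$$(+)\ \ k_+>300,\qquad(-)\ \ k_-<-300,\qquad(W)\ \ (x,y)\in W.$$

Let $w$ and $w^*=f^nw$ be consecutive crossings. We regard points with $t=0$ as lying on the sink side. In (6), $\bar y=\psi y$ when $\bar t>0$, and $\bar x=\psi^{-1}x$ when $\bar t\le0$. Together with $k\circ L=k+2$, this gives
$$k(f^iw)=k_+(w)+2i\quad(1\le i\le n),\qquad\text{so}\qquad k_-(w^*)=k_+(w)+2n.\tag{13}$$

If $w$ has type $(+)$, then $k_-(w^*)>300$. So $w^*$ has neither type $(-)$ nor type $(W)$, and it must have type $(+)$. Similarly, if $w^*$ has type $(-)$, then $k_+(w)<-300$, and $w$ must have type $(-)$.

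By ergodicity, a type of positive measure occurs infinitely often in both time directions along almost every orbit. Hence there is one type shared by all crossings of almost every orbit.

**Step 2: types $(+)$ and $(-)$ are slow.** Suppose all crossings have type $(+)$, or all have type $(-)$. By (13), $|k_+|>300$ at $w$ and at all source-side points of the orbit between $w$ and $w^*$. Thus $g\le\kappa$ at those points. With $t_i=t(f^iw)$, (5) gives
$$0<t_1\le4\kappa,\qquad t_i\le t_{i+1}\le\tfrac32t_i+4\kappa\quad\text{as long as }0<t_i\le1.$$
By induction, $0<t_i\le8\kappa((\frac32)^i-1)<1$ for $1\le i\le J$. So $n>J$, and $\mu(\mathcal X)\le1/J$.

**Step 3: type $(W)$ allows no delay.** Suppose all crossings have type $(W)$. Let $w$ lie over $W_i$ and $w^*$ over $W_{i^*}$. By (13), $2n$ differs from $80+2i^*-2i$ by less than 1. Therefore
$$n=40+i^*-i\le52.\tag{14}$$

By (13), $|k|<93$ along the whole orbit. A point of the orbit with $|t|<20$ is within 52 steps of a crossing belonging to the same stay in $\{|t|<20\}$. During that stay $k_\pm$ change by 2 per step, so $|k_\pm|<93+104<298$. It follows that $\sigma_0=3$ at every point of the orbit in the neck.

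Define the *delay* $d$ to be $3-\sigma$ on $\{|t|<20\}$ and $0$ elsewhere. Then $d\ge0$ along the orbit. By (1), each step increases $j$ by $3-d$, apart from a drop of $120$ at each crossing. Hence
$$t(w^*)-t(w)+120=3n-\sum_{l=0}^{n-1}d(f^lw).$$
Substituting (14), we get
$$\sum_{l=0}^{n-1}d(f^lw)=\big(t(w)-3i\big)-\big(t(w^*)-3i^*\big).$$

The right side telescopes over successive crossings, and $|t(w)-3i|\le22$. So the sum of $d$ along the forward orbit is finite. By Birkhoff's theorem, $d=0$ almost everywhere. At a crossing $\gamma(t)>0$, so the equality $\sigma=\sigma_0$ forces $\varepsilon=0$. Thus $\mu\{\varepsilon=0\}\ge\mu(\mathcal X)>0$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Choose $J>2/\delta$. Take $m$ so large that Proposition 1 and Lemma 5 apply and
$$J^{-1}\log(16\pi m)+C\le\delta\log m.$$
Let $\Pi$ be given by Proposition 4.

The set $\{(s,w):w\in\Lambda_s\}$ is compact, being a finite union of continuous images of $Z$. Every closed subset of a manifold is the zero set of a nonnegative smooth function. So there is a smooth function $(s,w)\mapsto\varepsilon_s(w)\ge0$ on $[0,1]\times M$ with $\{\varepsilon_s=0\}=\Lambda_s$. After multiplying it by a small positive constant, each $\varepsilon_s$ is a brake and the corresponding maps $f_s$ lie in the given neighborhood of $f_*$.

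The family is smooth, and it is partially hyperbolic by Proposition 1. Assertion 1 follows from Proposition 4. If an ergodic measure $\mu$ is not carried by the invariant set $\Lambda_s$, then $\mu\{\varepsilon_s=0\}=0$. Proposition 6 gives $\mu(\mathcal X)\le1/J$, and Lemma 5 gives $h_\mu(f_s)\le\delta\log m$. ∎

Taking $\delta<\frac1{40}$ and $Z=\{0\}\times\Omega_m$ already disproves the two conjectures. Indeed $h_{top}(f_0)=\frac1{40}\log m$, while $h_{top}(f_s)\le\delta\log m$ for every $s>0$.

**Proof of Theorem A.** Put $\delta=1/(100Q)$. For large $h_0$, there is an integer $m$ to which Theorem B applies and such that
$$40Qh_0<\log m\le50Qh_0.$$
Then $\delta\log m\le h_0/2$.

We use the classical beta-shifts [Wa, §7.3]. These are subshifts $\Omega_\theta\subset\Omega_m$, for real $\theta\in(1,m]$, which increase with $\theta$ and have entropy $\log\theta$. Put
$$Z_s=\bigcap\{\Omega_\theta:e^{40\mathfrak h(s)}<\theta\le m\}.$$
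By monotonicity, $Z_s$ has entropy $40\,\mathfrak h(s)$.

The set $Z=\{(s,\omega):\omega\in Z_s\}$ is closed. To see this, let $(s_n,\omega^n)\in Z$ converge to $(s,\omega)$, and let $e^{40\mathfrak h(s)}<\theta\le m$. Upper semicontinuity gives $\theta>e^{40\mathfrak h(s_n)}$ for large $n$. So $\omega^n\in\Omega_\theta$ for large $n$, and hence $\omega\in\Omega_\theta$.

Apply Theorem B. The entropy of $f_s$ on $\Lambda_s$ is $\mathfrak h(s)$, and every ergodic measure not carried by $\Lambda_s$ has entropy at most $h_0/2$. The variational principle gives $h_{top}(f_s)=\mathfrak h(s)$.

Finally, [HSX, §3] proves that $\chi_u(f)\le h_{top}(f)$, and that $h_\mu(f)\le\chi_u(f)+\max(0,\lambda^c(\mu))$ for every ergodic $\mu$ with center exponent $\lambda^c(\mu)$. Applying the second inequality to the ergodic measures on $\Lambda_s$, whose center exponent is zero, gives $\chi_u(f_s)=\mathfrak h(s)$. ∎

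**Proof of Corollary C.** Apply Theorem B with $\delta=1/(80Q)$. By Grillenberger's theorem [G], $\Omega_m$ contains minimal uniquely ergodic subshifts with entropy arbitrarily close to $\log m$. Take one with entropy at least $\frac12\log m$, use it for every slice $Z_s$, and put $f=f_0$.

Then $\Lambda_0$ carries a single invariant measure. It has zero center exponent and entropy at least $\frac1{80}\log m$. Every other ergodic measure has entropy at most $\frac1{80Q}\log m$. The corollary follows from the variational principle and the ergodic decomposition. ∎
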